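\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Free Group Factors from Negatively Curved $2$-Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that an icc group acts properly and cocompactly on a two-dimensional piecewise hyperbolic CAT$(-1)$ complex, with critical exponent less than $2$. We prove that its von Neumann algebra is isomorphic to $L(\F_2)$. The proof uses no splitting of the group and no passage to a subgroup of finite index. It also applies to Coxeter groups with large labels and to lattices in Fuchsian buildings of small thickness.
\end{abstract}

\maketitle

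\section{Introduction.}

The free group factors $L(\F_r)$, $1<r\leq\infty$, were recently shown to be mutually isomorphic \cite{openai}. It remains to understand which other groups produce this factor. An early instance of the problem is the question of de la Harpe and Voiculescu about Fuchsian groups \cite{dlHV}. Shlyakhtenko \cite{ShF} answered it for surface groups, by finding a free complement for the commutator in $L(\F_2)$. Limit groups are studied in \cite{limit}, and certain inductive limits of virtually free groups in \cite{ShV}.

There is an obstruction. If $\Gamma$ is infinite, finitely presented and sofic, and $\beta_1^{(2)}(\Gamma)=0$, then $L(\Gamma)$ is strongly $1$-bounded \cite{ShSofic}, and so is not a free group factor \cite{Jung}. This excludes cocompact lattices in $PSL_2(\mathbb{C})$. For a group acting on a metric space, consider the critical exponent
\[
\delta=\limsup_{R\to\infty}R^{-1}\log\#\{g\in\Gamma:d(o,go)\leq R\}.
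\]
It equals $1$ for cocompact lattices in $PSL_2(\mathbb{R})$ and $2$ for those in $PSL_2(\mathbb{C})$. One would like to know what happens between these values.

We settle this for two-dimensional complexes. We prove (Theorem \ref{thm:cat}) that if an icc group $\Gamma$ acts properly and cocompactly on a piecewise hyperbolic CAT$(-1)$ complex of dimension two, then
\[
\delta<2\quad\Longrightarrow\quad L(\Gamma)\cong L(\F_2).
\]
This is deduced from a general criterion, Theorem \ref{thm:main}. The criterion also covers the Coxeter groups on $k\geq3$ generators whose labels are finite and at least $(k+4)/2$, and uniform lattices in Fuchsian buildings of small thickness. These Coxeter groups have no nontrivial splitting, so the method of \cite{ShF} is unavailable. Nor would it suffice to treat a subgroup of finite index: it is not known whether a factor containing $L(\F_2)$ with finite index is a free group factor. We do not resolve that question, and we leave open the case of complexes of higher dimension.

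The proof has two parts. In the first, we start from the trivial connection on the complex and gradually give every face a holonomy, keeping these holonomies freely independent. The change made at a face is carried to infinity along a random tree. When the holonomies have become Haar unitaries, the relations of $\Gamma$ have disappeared, and we obtain
\[
L(\Gamma)*L(\F_\infty)\cong L(\F_\infty).
\]
Connections with free holonomies are familiar from the planar master field \cite{Levy}. The elementary deformations resemble Goldman's twist flows \cite{Goldman}, and moving faces to infinity along trees is the mechanism of the treeability results in \cite{CGMT}. In the second part we show that $L(\Gamma)$ absorbs $L(\F_\infty)$. Here we follow \cite{openai} in using cocycles that are small on generators and not small on a long word, and \cite{ShS} in rotating such a word into a free variable. Since $\beta_1^{(2)}(\Gamma)$ may be small, we perform this rotation in one small corner at a time.

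\section{Flows along rays.}

\subsection{Rays in a CAT$(0)$ complex.\label{sub:rays}}

Throughout, $X$ is a locally finite CAT$(0)$ complex of dimension two. Each face is either a convex Euclidean or hyperbolic polygon, or a polygon made of equilateral Euclidean triangles around a common center, which is not counted as a vertex. An infinite hyperbolic group $\Gamma$ acts properly and cocompactly on $X$ by cellular isometries. We will use the Haagerup inequality for hyperbolic groups \cite{dlH}:
\begin{equation}\label{eq:RD}
\Vert\lambda(\kappa)\Vert^2\leq C\sum_{g\in\Gamma}|\kappa(g)|^2(1+|g|)^4.
\end{equation}

Fix a vertex $o$ and orient each face arbitrarily. Choose equivariantly an interior \emph{marked point} $x_f$ in each face $f$, taking the center for faces of the second kind. For a set $E$ of faces let $X_E=X\setminus\{x_f:f\in E\}$. Let $X^*$ be the complement of all the marked points.

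A \emph{ray} from $f$ is a properly embedded tree $T\subset X$, rooted at $x_f$, with the following properties. It contains no vertex and no other marked point. It meets each face in finitely many disjoint arcs. These join boundary points of the face, except for one arc which joins $x_f$ to $\partial f$. Finally, at each point where $T$ meets an edge, exactly one arc arrives from each adjacent face. Thus $T$ has a two-sided collar. We coorient it so that a small positive circle around $x_f$ crosses it with sign $+1$. For $y\in T$, the \emph{branch} $\beta_y$ is the path in $T$ from $y$ to the root.

A ray is \emph{straight} if its branches are geodesics, except that where a geodesic would run through a marked point, the ray goes around it along a small arc. The size of these arcs is irrelevant, and we shrink them when convenient.

For all but countably many directions at $x_f$, no geodesic starting in that direction meets a vertex or another marked point. The union of all such geodesics is then a straight ray, by uniqueness of geodesics. Hence for any $y\neq x_f$ there is a ray $T$ of this kind whose direction makes an angle at least $2\pi/3$ with $[x_f,y]$. We say that it \emph{points away from} $y$. By the CAT$(0)$ law of cosines,
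\begin{equation}\label{eq:away}
d(y,z)\geq d(y,x_f)+\tfrac12d(x_f,z),\qquad z\in T.
\end{equation}

Our hypothesis will be the following.
\begin{itemize}
\item[(R)] Each face $f$ has a random straight ray $T_f$ such that the numbers $a(e,f)=\E\,\#(T_f\cap e)$, indexed by the edges $e$, satisfy
\[
\sum_e a(e,f)^2\exp(\epsilon\, d(e,x_f))<\infty\qquad\text{for some }\epsilon>0.
\]
\end{itemize}
After averaging over the finite stabilizers, we may assume that $gT_f$ has the law of $T_{gf}$. The same sum then converges when $e$ is fixed and $f$ varies. All our paths will start and end at points which almost surely lie on no $T_f$. Such points are dense and include the vertices.

A \emph{tail} is a path which ends at a marked point and otherwise lies in $X^*$. Tails are taken up to homotopy through tails with the same endpoints. The \emph{lasso} $\ell_\beta$ of a tail $\beta$ follows $\beta$, goes once positively around the marked point, and returns. A tail \emph{misses} $T$ if it does so apart from its endpoint.

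Let $T$ be a ray from $f\in E$. A regular neighborhood of $T$ is contractible, and its frontier is a tree. Removing $x_f$ from the neighborhood leaves a homotopy circle. Thus $X_E\setminus T$ is connected, and van Kampen's theorem gives
\begin{equation}\label{eq:vK}
\pi_1(X_E\setminus T)\cong\pi_1(X_{E\setminus\{f\}}),\qquad\pi_1(X_E)=\pi_1(X_E\setminus T)*\langle\ell_\beta\rangle,
\end{equation}
where $\beta$ is any tail to $x_f$ missing $T$. For finite $E$, call a family of tails $\beta_f$ from a common point to $x_f$, $f\in E$, a \emph{basis} if their lassos freely generate $\pi_1(X_E)$. By (\ref{eq:vK}) and induction on $|E|$, bases exist. Moreover, $\beta$ belongs to a basis all of whose members miss $T$.

\subsection{Free fields.}

Let $Q=*_fW^*(H_f)$, where the $H_f$ are free self-adjoint elements, uniformly distributed on $[-\pi,\pi]$. The group acts on $Q$ by $\sigma_g(H_f)=\pm H_{gf}$, the sign recording whether $g$ respects the chosen orientations.

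A \emph{field} $A=(U,H)$ with \emph{fluxes} $t_f\in\mathbb{R}$ assigns a unitary $U(\gamma)\in Q$ to each homotopy class of paths in $X^*$. It also assigns to each tail $\beta$ a self-adjoint $H(\beta)\in Q$, uniformly distributed on $[-\pi,\pi]$. We require that
\[
U(\gamma\gamma')=U(\gamma)U(\gamma'),\qquad H(\gamma\beta)=U(\gamma)H(\beta)U(\gamma)^*,\qquad U(\ell_\beta)=\exp(it_fH(\beta)),
\]
where $\beta$ ends at $x_f$. The \emph{trivial field} has $U=1$, $H(\beta)=H_f$ and $t_f=0$.

A field is \emph{free} if only finitely many fluxes are nonzero and, for each finite set $E$ containing the faces with nonzero flux, there is a basis for which the $H(\beta_f)$, $f\in E$, are freely independent. The trivial field is free.

\begin{lem}\label{lem:free}
In a free field, the elements $H(\beta_f)$ are freely independent for every such basis. Let moreover $T$ be a ray from $f$, and let $\beta$ be a tail from a point $p$ to $x_f$ missing $T$. Denote by $N_T$ the von Neumann algebra generated by the values of the field on the loops at $p$ missing $T$, and on the tails missing $T$ from $p$ to marked points other than $x_f$. Then $H(\beta)$ is free from $N_T$.
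\end{lem}

\begin{proof}
The lassos of two bases differ by an automorphism of a free group which takes each generator to a conjugate of itself. By Humphries' theorem \cite{Humphries}, such an automorphism is a product of moves which conjugate one generator by another generator or its inverse. Such a move conjugates $H(\beta_f)$ by a unitary in $W^*(H(\beta_{f'}))$, $f'\neq f$, and so preserves freeness.

For the second assertion, take $E$ large and extend $\beta$ to a basis missing $T$. By (\ref{eq:vK}), any given finite set of generators of $N_T$ lies in the algebra generated by the values of $H$ on the other members of the basis.
\end{proof}

For a ray $T$ and a path or tail $\gamma$ transverse to it, put
\[
V^T_\gamma=\sum_{y\in\gamma\cap T}\epsilon_yH(\gamma_y\beta_y).
\]
Here $\epsilon_y$ is the sign of the crossing, and $\gamma_y$ is the part of $\gamma$ before $y$. Each lift of $T$ to the universal cover of $X^*$ determines a single tail, so $V^T_\gamma$ depends only on the homotopy class of $\gamma$. The one exception is a tail $\beta$ ending at the root. There $V^T_\beta$ is defined up to multiples of $H(\beta)$, which will not matter. Let $V^f=\E V^{T_f}$, and consider the equations
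\begin{equation}\label{eq:flow}
\dot U(\gamma)=iV_\gamma U(\gamma),\qquad\dot H(\beta)=i[V_\beta,H(\beta)].
\end{equation}

\begin{lem}\label{lem:flow}
Let $E$ be finite. Then (\ref{eq:flow}) with $V=\sum_{f\in E}V^f$ defines a flow $\Phi^E_t$ on fields. It adds $t$ to the flux of each face in $E$, fixes the other fluxes, and preserves freeness.

Let $B$ be an open ball containing $x_f$ for all $f\in E$. Then the values on paths and tails in $B$ evolve autonomously. Each value of $\Phi^E_tA$ on a loop or tail at $p$ in $B$ is a norm limit, uniformly in $A$, of fixed polynomials in finitely many values of $A$ on loops and tails at $p$ in $B$.
\end{lem}

\begin{proof}
First take $V=V^T$ for a single ray $T$ from $f$. By (\ref{eq:vK}), there is a unique field which agrees with $A$ on all paths and tails missing $T$, and has flux $t_f+t$ at $f$. It solves (\ref{eq:flow}). Indeed, both $-i\dot U(\gamma)U(\gamma)^*$ and $V^T_\gamma$ satisfy the cocycle identity $V_{\gamma\gamma'}=V_\gamma+U(\gamma)V_{\gamma'}U(\gamma)^*$. Both vanish on paths missing $T$, and both equal $H(\beta)$ on $\ell_\beta$. This flow preserves freeness, since it does not change $H$ on a basis missing $T$.

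Now fix finitely many paths and tails in $B$. At each of their initial points, adjoin a finite generating set of $\pi_1(B\cap X^*)$ and a tail in $B$ to each marked point of $B$. Since $B$ is convex, a branch of $T_f$, $f\in E$, which starts in $B$ stays in $B$. Only finitely many classes $\gamma_y\beta_y$ occur, their lengths and winding being bounded. So (\ref{eq:flow}) is a closed polynomial system for these finitely many values.

The vector field of this system is the mean of a random vector in a finite-dimensional space. It is therefore a finite positive combination of vector fields of single rays. By the Lie product formula, its flow is a norm limit of compositions of the flows constructed above. The relations defining a field, and freeness, pass to such limits. The solutions obtained from different choices are consistent by uniqueness. The statement about polynomials follows from Euler's method, since all norms remain constant.
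\end{proof}

\subsection{Estimates on the flows.}

We need a variant of Voiculescu's estimate for sums of free variables.

\begin{lem}\label{lem:sum}
Let $N_0,W^*(h_1),\dots,W^*(h_n)$ be free subalgebras of a tracial von Neumann algebra $N$. Assume that $h_j=h_j^*$, $\tau(h_j)=0$ and $\Vert h_j\Vert\leq\pi$. Let $v_j\in N_0$ be unitaries. Then for every vector $w$ in a multiple of the coarse $N$-bimodule,
\[
\Big\Vert\sum_jc_j[v_jwv_j^*,h_j]\Big\Vert\leq4\pi\Big(\sum_j|c_j|^2\Big)^{1/2}\Vert w\Vert.
\]
\end{lem}

\begin{proof}
Put $b_j=v_j\otimes(v_j^*)^{\mathrm{op}}$. By symmetry, it is enough to bound the minimal norm of $\sum c_jh_jb_j$ by $2\pi\Vert c\Vert_2$. On the free product Hilbert space, let $P_j$ project onto the reduced words whose first letter lies in $W^*(h_j)$. Then $(1-P_j)h_j(1-P_j)=0$, so
\[
h_jb_j=P_jh_jb_j+(1-P_j)h_jP_jb_j.
\]
The first terms have mutually orthogonal ranges. The second terms have mutually orthogonal initial spaces, because $P_jN_0P_k=0$ for $j\neq k$.
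\end{proof}

\begin{lem}\label{lem:cauchy}
Assume (R), and let $E_R=\{f:d(o,x_f)<R\}$. Let $x(A)$ denote the value of a field $A$ on a fixed path or tail starting at $o$. Then there are numbers $\epsilon_R\to0$ such that
\[
\Vert x(\Phi^{E'}_tA)-x(\Phi_t^{E_R}A)\Vert_2\leq\epsilon_R
\]
for all finite $E'\supset E_R$, all free fields $A$, and all $|t|\leq1$.
\end{lem}

\begin{proof}
Write $E=E_R$, and let $B$ be the open ball of radius $R$ about $o$. We take $R$ so large that $B$ contains the given path or tail. Constants $C$ will not depend on $R$, $E'$ or $A$. We have
\begin{equation}\label{eq:duhamel}
\frac{d}{du}\,x(\Phi^E_{t-u}\Phi^{E'}_uA)=\sum_{f\in E'\setminus E}r_f,
\end{equation}
where $r_f$ is the derivative of $x\circ\Phi^E_{t-u}$ at the free field $A'=\Phi^{E'}_uA$, in the direction given by $V^f$. We will show that the $r_f$ are orthogonal and that their norms are dominated by a fixed square-summable sequence.

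\emph{Local generators.} Take a sufficiently fine separated net in $B$, containing $o$ and, in the case of a path, its other endpoint. Let $\mathcal{S}$ consist of the geodesic segments between nearby net points (making a small detour at any marked point on the way), the short tails from net points to nearby marked points of $B$, and the lassos of these tails in both directions. By convexity and cocompactness, this finite set has the following properties.
\begin{itemize}
\item Its elements lie in $B$ and have diameter at most $C$. At most $C$ of them meet any unit ball. Each crosses any arc of a straight ray at most $C$ times.
\item If $s\in\mathcal{S}$ crosses $T_{f'}$ at $y$, with $f'\in E$, then $s_y\beta_y$ is homotopic to a product $s_1\cdots s_n$ of elements of $\mathcal{S}$. This product follows $\beta_y$ at distance at most $C$, and uses each letter at most $C$ times.
\end{itemize}
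Let $p_s$ be the initial point of $s$. Let $a(s,f)$ be the expected number of crossings of $s$ with $T_f$. It is at most $C\sum a(e,f)$, the sum being over the edges within distance $C$ of $s$.

The flows commute with gauge transformations, which replace $U(\gamma)$ by $W(p)U(\gamma)W(p')^*$ for $\gamma$ from $p$ to $p'$, and conjugate $H$ accordingly. We may therefore assume that $U=1$ in the field $A'$ on a chosen path in $B$ from $o$ to each net point. All values of $A'$ on $\mathcal{S}$ then lie in the algebra $N_B$ generated by its values on loops and tails at $o$ in $B$. They remain in $N_B$ under $\Phi^E$.

\emph{Orthogonality.} Let $f\in E'\setminus E$. Choose a ray from $f$ pointing away from $o$, and let $N_f$ be the algebra which Lemma \ref{lem:free} associates to this ray, the point $o$ and the field $A'$. By (\ref{eq:away}), the ray meets the closed ball $\bar B_f$ of radius $d(o,x_f)$ about $o$ only at $x_f$. Thus $N_B\subset N_f$. If $\beta$ is a tail from $o$ to $x_f$ in $\bar B_f$, then $H(\beta)$ is centered and free from $N_f$. Hence
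\[
\mathcal{H}_f=\overline{\operatorname{span}}\;N_fH(\beta)N_f
\]
is a coarse $N_f$-bimodule, orthogonal to $L^2(N_f)$.

A branch of $T_f$ starting in $B$ stays in $\bar B_f$. So $V^f_s\in\mathcal{H}_f$ for all $s\in\mathcal{S}$. The linearization of $\Phi^E$ has coefficients in $N_B$, whence $r_f\in\mathcal{H}_f$. Suppose that $f'\in E'\setminus E$ is another face with $d(o,x_{f'})\leq d(o,x_f)$. The same argument gives $V^{f'}_s\in N_f$, and so $r_{f'}\in L^2(N_f)$. Therefore the $r_f$ are pairwise orthogonal.

\emph{The linearized equation.} Fix $f\in E'\setminus E$, and denote by $\delta$ the corresponding variation along the $\Phi^E$-orbit of $A'$. Define $w_s\in\mathcal{H}_f$ by $\delta U(s)=iw_sU(s)$ if $s$ is a path, and by $w_s=\delta H(s)$ if $s$ is a tail. Initially $\Vert w_s\Vert_2\leq Ca(s,f)$. In these two cases (\ref{eq:flow}) gives, respectively,
\[
\dot w_s=i[V_s,w_s]+\delta V_s,\qquad\dot w_s=i[V_s,w_s]+i[\delta V_s,H(s)].
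\]
The first term on each right side is skew-adjoint in $w_s$. So $\Vert w_s\Vert_2$ changes at rate at most $2\pi\Vert\delta V_s\Vert_2$. We claim that
\begin{equation}\label{eq:kernel}
\Vert\delta V_s\Vert_2\leq C\sum_{s'\in\mathcal{S}}k(s,s')\Vert w_{s'}\Vert_2,\qquad k(s,s')^2=\sum_{f':\ d(s',[p_s,x_{f'}])\leq C}a(s,f')^2.
\end{equation}

If $s_y\beta_y=s_1\cdots s_n$ and $v_j=U(s_1\cdots s_{j-1})$, then
\[
\delta H(s_y\beta_y)=\sum_{j<n}i[v_jw_{s_j}v_j^*,H(s_y\beta_y)]+v_nw_{s_n}v_n^*.
\]
We substitute this into $\delta V_s$ and collect the terms containing a given $w_{s'}$. Only the faces $f'\in E$ appearing in $k(s,s')$ contribute, each with total weight at most $Ca(s,f')$. There are boundedly many faces within any fixed distance of $s'$, and for these the triangle inequality suffices. This takes care of all the terms $v_nw_{s_n}v_n^*$.

For the remaining faces, convexity of the norm allows us to retain one term per face. So we must estimate
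\begin{equation}\label{eq:oneterm}
\sum_{f'}c_{f'}[v_{f'}w_{s'}v_{f'}^*,h_{f'}],\qquad|c_{f'}|\leq Ca(s,f').
\end{equation}
Here $h_{f'}$ is the value of $H$ on a tail which follows $s$ to a point $y_{f'}$ and then the geodesic to $x_{f'}$. The unitary $v_{f'}$ is the value of $U$ on a path from $p_s$ to $p_{s'}$ which stays within distance $d(p_s,s')+C$ of $p_s$. Write $v_{f'}=v'_{f'}v_0$, where $v_0$ is one of the $v_{f'}$. The $v'_{f'}$ are then values on loops at $p_s$. Let $N_0$ be the algebra they generate.

Divide the faces into boundedly many classes, so that the marked points in each class are far apart. Order each class by distance from $p_s$. For $f'$ in a class, let $T$ be a ray from $f'$ pointing away from $y_{f'}$. Since $d(p_s,x_{f'})\geq d(p_s,s')+d(s',x_{f'})-C$ and $x_{f'}$ is far from $s'$, (\ref{eq:away}) shows that the loops defining $N_0$ miss $T$. So does the tail defining $h_{f'}$.

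Suppose that $T$ meets the tail of an earlier face $f''$ at a point $z$. Then
\[
d(p_s,x_{f'})+\tfrac12d(x_{f'},z)-C\leq d(p_s,z)\leq d(p_s,x_{f''})-d(z,x_{f''})+C.
\]
This forces $d(x_{f'},x_{f''})\leq4C$, which is excluded by the choice of classes. The field remains free along the flow. So Lemma \ref{lem:free} shows that $h_{f'}$ is free from the algebra generated by $N_0$ and the earlier $h_{f''}$. Applying Lemma \ref{lem:sum} to $v_0w_{s'}v_0^*$ in each class, we bound (\ref{eq:oneterm}) by $Ck(s,s')\Vert w_{s'}\Vert_2$. This proves (\ref{eq:kernel}).

\emph{Conclusion.} Choose $g_s,g_f\in\Gamma$ taking $o$ to within distance $C$ of $s$ and of $x_f$. These assignments are boundedly-to-one. Let $a(f)$ be the sum of $a(e,f)$ over the edges within distance $C$ of $o$, and put
\[
\kappa(g)^2=\sum_{f:\ d(go,[o,x_f])\leq C}a(f)^2.
\]
If $C$ is large enough, then $k(s,s')\leq C\kappa(g_s^{-1}g_{s'})$ and $a(s,f)\leq C\kappa(g_s^{-1}g_f)$. By (R),
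\[
\sum_g\kappa(g)^2(1+|g|)^4\leq C\sum_fa(f)^2(1+d(o,x_f))^5<\infty.
\]
Hence, by (\ref{eq:RD}), the nonnegative matrix $K(g,g')=\kappa(g^{-1}g')$ is bounded on $\ell^2(\Gamma)$. Gronwall's inequality gives $\Vert w_s\Vert_2\leq C(\exp(CK)K)(g_s,g_f)$ for times of absolute value at most $1$.

The given path or tail is a product of boundedly many elements of $\mathcal{S}$, all at bounded distance from $o$. Thus $\Vert r_f\Vert_2\leq\psi(g_f)$, where $\psi\in\ell^2(\Gamma)$ is a multiple of a fixed finite sum of rows of $\exp(CK)K$. By (\ref{eq:duhamel}) and orthogonality, we may take $\epsilon_R^2=\sum_{f\notin E_R}\psi(g_f)^2$.
\end{proof}

Let $G$ be the group of pairs $(\gamma,g)$, where $g\in\Gamma$ and $\gamma$ is a homotopy class of paths in $X^*$ from $o$ to $go$. The product is $(\gamma,g)(\gamma',g')=(\gamma\cdot g\gamma',gg')$. Since $X^*$ deformation retracts to the $1$-skeleton, $G$ acts properly and cocompactly on the universal cover of the $1$-skeleton, which is a tree.

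\begin{thm}\label{thm:stable}
If (R) holds, then $Q\rtimes_\sigma\Gamma\cong L(G)$.
\end{thm}

\begin{proof}
Let $A^E=(U^E,H^E)$ be the image of the trivial field under $\Phi^E_1$. By Lemma \ref{lem:cauchy}, its values converge in $L^2$ along the net of all finite sets $E$. The limit is a field $A=(U,H)$ all of whose fluxes equal $1$. Reversing the orientation of a face changes the sign of both $H$ and $\epsilon_y$. Therefore $\sigma_g(U^E(\gamma))=U^{gE}(g\gamma)$, and in the limit $\sigma_g(U(\gamma))=U(g\gamma)$. It follows that
\[
(\gamma,g)\mapsto U(\gamma)u_g
\]
is a unitary representation of $G$ in $Q\rtimes\Gamma$. Its trace vanishes when $g\neq1$.

Let $\gamma$ be a nontrivial loop in $X^*$. Choose a closed ball $\bar B$ containing $\gamma$, with no marked point on its boundary. For large $E$, radial retraction maps $X_E$ into $\bar B\cap X^*$, so $\gamma$ is nontrivial in $\pi_1(X_E)$. Since $A^E$ is free, $U^E(\gamma)$ is then a nontrivial word in free Haar unitaries. Hence $\tau(U(\gamma))=0$, and the representation generates an algebra $N\cong L(G)$.

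For every tail $\beta$ from $o$, the algebra $N$ contains $H(\beta)=-i\log U(\ell_\beta)$. Let $x$ denote evaluation on a tail from $o$ to $x_f$. For $E\supset E_R$ we have $x(\Phi^E_{-1}A^E)=H_f$, so Lemma \ref{lem:cauchy} gives
\[
\Vert H_f-x(\Phi_{-1}^{E_R}A^E)\Vert_2\leq\epsilon_R.
\]
As $E$ increases, $x(\Phi_{-1}^{E_R}A^E)$ converges in $L^2$ to an element of $N$, by the last assertion of Lemma \ref{lem:flow}. Letting $R\to\infty$ we get $H_f\in N$. Thus $Q\subset N$, and consequently $u_g\in N$ for all $g$.
\end{proof}

\section{Free absorption.}

In this section we assume that $\Gamma$ is icc and that (R) holds. In particular, $\Gamma$ is nonamenable. Put $M=L(\Gamma)$. Call a cocycle $b:\Gamma\to\ell^2(\Gamma,\mathbb{R})$ for the left regular representation \emph{rapidly decreasing} if $\sum_hb(g)(h)^2(1+|h|)^n<\infty$ for all $g$ and $n$. By (\ref{eq:RD}), its values then belong to $M$.

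\begin{lem}\label{lem:cocycles}
There are elements $g_n\in\Gamma$ and rapidly decreasing cocycles $b_n$ such that $\Vert b_n(g)\Vert_2\to0$ for each $g$, while $\eta_n=b_n(g_n)$ satisfies $\eta_n(1)=1$ and $\sup_n\Vert\eta_n\Vert_2<\infty$.
\end{lem}

\begin{proof}
We first find a real function $\psi$ on the vertices which has no limit at infinity, and whose gradient is square-summable against every polynomial weight. Let $\omega_f(e)$ be the expected algebraic crossing number of the edge $e$ with $T_f$. Its coboundary is the indicator $1_f$ of the face $f$. So $u_f(v)=\exp(2\pi i\int_o^v\omega_f)$ is well defined, and $|du_f(e)|\leq2\pi a(e,f)$. If some $u_f$ has no limit at infinity, we take its real or imaginary part.

Otherwise, each $u_f$ is a constant multiple of $\exp(2\pi i\psi_f)$ with $\psi_f\to0$. Then $\omega_f-d\psi_f$ is integer valued and tends to zero. It therefore has finite support, and its coboundary is $1_f$. Hence $H^2_c(X;\mathbb{R})=0$. The groups $H^*_c(X;\mathbb{R})=H^*(\Gamma;\mathbb{R}\Gamma)$ cannot all vanish, because $\Gamma$ is of type FP over $\mathbb{R}$. So $H^1_c(X;\mathbb{R})\neq0$, and we take a primitive of a finitely supported cocycle representing a nonzero class.

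The formula $b(g)(h)=\psi(h^{-1}go)-\psi(h^{-1}o)$ now defines a rapidly decreasing cocycle which is not a coboundary. Let $F$ be a finite symmetric generating set. By nonamenability the coboundaries are closed. Thus $b(g)=b'(g)+u_g\zeta-\zeta$, where $\zeta\in\ell^2(\Gamma)$, $b'\neq0$ and $\sum_{s\in F}b'(s)=0$. Choose a projection $p\in M$ such that the operators $b'(s)p$, $s\in F$, are bounded and not all zero.

Along the simple random walk $W_n$, the process $m_n=b'(W_n)p$ is a martingale whose increments are bounded in operator norm. We have $\E\Vert m_n\Vert_2^2=\alpha n$ with $\alpha>0$. In the expansion of $\E\Vert m_{n+1}\Vert_4^4$, the terms linear in the increment vanish. Hence $\E\Vert m_{n+1}\Vert_4^4\leq\E\Vert m_n\Vert_4^4+C(n+1)$, and $\E\Vert m_n\Vert_4^4\leq Cn^2$.

By the Paley--Zygmund inequality there are $g_n\in\Gamma$ such that a fixed positive proportion of the singular values of $b'(g_n)p$ exceed a fixed positive multiple of $\sqrt n$. Since $b-b'$ is bounded in $L^2$, the same holds for $b(g_n)$ when $n$ is large. Thus, for some $\alpha'>0$, the spectral projection $q_n$ of $|b(g_n)^*|$ for $[\alpha'\sqrt n,\infty)$ has trace at least $\alpha'$. By polar decomposition there is $h_n\in M$, with real coefficients, such that
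\[
b(g_n)h_n=q_n/\tau(q_n),\qquad\Vert h_n\Vert_2\leq Cn^{-1/2}.
\]
Approximate $h_n$ closely enough in $L^2$ by $h'_n\in\mathbb{R}\Gamma$, and let $b_n(g)=b(g)h'_n/\tau(b(g_n)h_n')$.
\end{proof}

Let $c$ be a circular element free from $M$, with $\tau(c^*c)=1$. Put $\tilde M=W^*(M,c)$, and let $\mathcal{P}$ be the $*$-algebra generated by $\mathbb{C}\Gamma$ and $c$. The next lemma extends a construction of \cite{ShLower,ShS} to cocycles of infinite support.

\begin{lem}\label{lem:derivation}
Let $b$ be a rapidly decreasing cocycle, let $g\in\Gamma$, and let $\phi=\sum\phi(h)u_h\in\mathbb{C}\Gamma$ be self-adjoint. Put $Y=\phi cu_g^*+u_gc^*\phi$, and define a $*$-derivation $D:\mathcal{P}\to\tilde M$ by
\[
D(u_k)=i\sum_hb(k)(h)\,u_hYu_h^*u_k,\qquad D(c)=i\sum_h\phi(h)\,b(hg)(h)\,u_{hg}.
\]
Then there is a one-parameter group of trace-preserving automorphisms $\theta_t$ of $\tilde M$ such that $\frac{d}{dt}\theta_t(x)=\theta_t(Dx)$ in $L^2$ for all $x\in\mathcal{P}$.
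\end{lem}

\begin{proof}
The series converges in norm, since for each $l\in\Gamma$ the conjugates of $u_lcu_g^*$ by the $u_h$ form a free circular family. The Leibniz rule on $\mathbb{C}\Gamma$ is the cocycle identity.

We chose $D(c)$ so that $\tau(D(c^*u_k))=0$ for all $k$. This says that $-D(c)^*$ and $-D(c)$ are the conjugate variables of the two derivations on $\mathbb{C}\Gamma$ given by the coefficients of $c$ and $c^*$ in $D$. They remain so after the free variable $c$ is adjoined and annihilated by these derivations \cite{Voi}. As in \cite[Proposition 21]{ShLower}, it follows that $\tau\circ D=0$: in a monomial, the terms which pair the new circular letter with a given old one cancel the term in which $D$ acts on that old letter. So $D$ is skew-symmetric. We show that it is essentially skew-adjoint.

The space $L^2(\tilde M)$ has an orthonormal basis of Wick words $u_{k_0}c_1u_{k_1}\cdots c_nu_{k_n}$, with $c_j\in\{c,c^*\}$, and these span $\mathcal{P}$. By parity and skew-symmetry, $D=L-L^*$ on $\mathcal{P}$, where $L$ raises $n$ by one. Spell each $k_j$ as a fixed geodesic word. A Wick word is then a string of length $n+\sum|k_j|$, and $L=\sum_{r,j}L_{r,j}$. Here $L_{r,j}$ replaces the $j$-th letter, if it is a generator $s$, by the part of $D(u_s)$ with $|h|=r$.

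Let $\epsilon_r=\max_s\Vert\lambda(b(s)1_{|h|=r})\Vert$. By (\ref{eq:RD}) this sequence decays faster than any power of $r$. On the words with a given number of circular letters before position $j$, Fell's absorption principle bounds $L_{r,j}$ by $C\epsilon_r$. Each output word is compatible with at most $C(r+1)$ values of that number. Thus $\Vert L_{r,j}\Vert\leq C(r+1)\epsilon_r$. Consequently $L_r=\sum_jL_{r,j}$ has norm at most $Cl(r+1)\epsilon_r$ on the words of length at most $l$. It changes the length by at most $C(r+1)$.

Let $\chi_l$ multiply a word of length $l'$ by $\min(1,\max(0,2-l'/l))$. Splitting $L_r$ according to the change in length, we obtain $\Vert[L_r,\chi_l]\Vert\leq C(r+1)^4\epsilon_r$, uniformly in $l$. So the commutators $[D,\chi_l]$ are uniformly bounded. They tend to zero on $\mathcal{P}$, and hence strongly. If $D^*\zeta=\pm\zeta$, then
\[
\pm\Vert\chi_l\zeta\Vert_2^2=\operatorname{Re}\langle D\chi_l^2\zeta,\zeta\rangle=\operatorname{Re}\langle[D,\chi_l]\chi_l\zeta,\zeta\rangle\to0,
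\]
and $\zeta=0$, as required.

We now use the theorem of Bratteli and Robinson \cite{BR}. It states that if a $*$-derivation of a von Neumann algebra with a cyclic trace vector $\Omega$ is implemented by an operator which annihilates $\Omega$ and is essentially self-adjoint on $\mathcal{P}\Omega$, where $\mathcal{P}$ is the weakly dense domain, then the resulting unitary group normalizes the algebra. We take $\theta_t=\operatorname{Ad}\exp(t\bar D)$.
\end{proof}

\begin{thm}\label{thm:absorb}
If $\Gamma$ is icc and (R) holds, then $L(\Gamma)\cong L(\Gamma)*L(\F_\infty)$.
\end{thm}

\begin{proof}
Take $b_n$, $g_n$, $\eta_n$ from Lemma \ref{lem:cocycles}, and fix $t=1/m$ with $m$ a positive integer. Constants $C$ will not depend on $m$.

An icc hyperbolic group contains a malnormal infinite cyclic subgroup \cite{Ols}. It has infinitely many conjugates, and they meet trivially in pairs. So, after passing to a subsequence, one conjugate $Z$ satisfies $\Vert\eta_n1_{Z\setminus\{1\}}\Vert_2\leq t$ for all $n$. Choose a projection $p\in L(Z)$ of trace $t$, and $\phi\in\mathbb{C}Z$ with $0\leq\phi\leq1$ and $\Vert\phi-p\Vert_2\leq t^2$.

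Let $D$ be the derivation associated to $b_n$, $g=g_n$ and $\phi$, and write $\eta=\eta_n$. As $n\to\infty$,
\[
\Vert D(u_k)\Vert_2\leq2\Vert b_n(k)\Vert_2\to0,\qquad\Vert D(c)-i\phi u_g\Vert_2\to0.
\]
The second limit holds because $b_n(hg)(h)=b_n(h)(h)+1$. Moreover,
\[
-i\phi D(u_g)=\phi^2c+\sum_{h\neq1}\eta(h)\,\phi u_h\phi\,c\,u_{g^{-1}h^{-1}g}+\sum_h\eta(h)\,\phi u_{hg}\,c^*\,\phi u_{h^{-1}g}.
\]

In each sum, the terms with $h\in Z\setminus\{1\}$ contribute at most $t$ in $L^2$. The term $h=1$ in the second sum has norm $\Vert\phi\Vert_2^2$. The terms with $h\notin Z$ contribute at most $\Vert\phi\Vert_2^2\Vert\eta\Vert_2$ to each sum. Indeed, by malnormality, both of the maps
\[
(z,z',h)\mapsto(zhz',\,g^{-1}h^{-1}g),\qquad(z,z',h)\mapsto(zhg,\,z'h^{-1}g)
\]
are injective on $Z\times Z\times(\Gamma\setminus Z)$. Hence, for large $n$,
\[
\Vert D(\phi u_g)-i\phi c\Vert_2\leq Ct,\qquad\Vert D(\phi c)-i\phi u_g\Vert_2\leq Ct.
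\]

Thus $\phi u_g\pm\phi c$ are eigenvectors of $D$ with eigenvalues $\pm i$, up to an error $Ct$. Put $\theta=\theta_{\pi/2}$ and $y=-ipu_g\in pM$. As $n\to\infty$, the restriction of $\theta$ to $M$ tends pointwise in $L^2$ to the inclusion. For large $n$,
\begin{equation}\label{eq:corner}
\Vert\theta(y)-pc\Vert_2\leq Ct,\qquad\Vert\theta((1-p)c)-(1-p)c\Vert_2\leq Ct^2.
\end{equation}
The second bound follows from $\Vert D((1-\phi)c)\Vert_2\leq\Vert\phi-\phi^2\Vert_2+o(1)$.

We can conjugate $\theta$ by an automorphism of $\tilde M$ which fixes $c$ and is inner on the factor $M$. So (\ref{eq:corner}) can be achieved for every projection $p\in M$ of trace $t$, with $\theta$ as close to the identity as we wish on any finite subset of $M$.

Write $1=p_1+\dots+p_m$ with projections of trace $t$, and let $\mathcal{F}\subset M$ be finite. Choose successively $\theta^{(j)}$ and $y_j\in p_jM$ satisfying (\ref{eq:corner}) for $p_j$. We require $\theta^{(j)}$ to move $\mathcal{F}$, all the $p_i$, and $y_1,\dots,y_{j-1}$ arbitrarily little. Then $\Theta=\theta^{(1)}\circ\dots\circ\theta^{(m)}$ almost fixes $\mathcal{F}$, and
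\[
\Vert\Theta(y_j)-p_jc\Vert_2\leq Ct+Cmt^2=2Ct.
\]
Up to an arbitrarily small error, this difference lies in $p_jL^2(\tilde M)$. These subspaces are orthogonal. Therefore $\Vert\Theta(\sum_jy_j)-c\Vert_2\leq Cm^{-1/2}$.

Since $m$ was arbitrary, there are automorphisms $\Theta$ of $\tilde M$ which almost fix a given finite subset of $M$, and for which $E_{\Theta(M)}(c)$ is arbitrarily close to $c$. This element has norm at most $2$. So any given polynomial in $M$, $c$ and $c^*$, and hence any given element of $\tilde M$, can be made arbitrarily close to $\Theta(M)$. This is the automorphism approximation property of the inclusion $M\subset\tilde M$, and by \cite[Proposition 1.1]{ShS} it implies that $M\cong\tilde M=M*L(\F_2)$. Finally, $L(\F_2)\cong L(\F_\infty)$ by \cite{openai}.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma$ and $X$ be as in \S\ref{sub:rays}. If $\Gamma$ is icc and (R) holds, then $L(\Gamma)\cong L(\F_2)$.
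\end{thm}

\begin{proof}
Each $H_f$ is an odd increasing function of a semicircular element. Thus $\sigma$ is the free Bogoliubov action of the signed permutation representation $\rho$ on the faces. The stabilizers are finite, so $\rho$ is contained in a multiple of the real regular representation $\lambda$, and $\rho\oplus\lambda^{\oplus\infty}\cong\lambda^{\oplus\infty}$. Passing to Bogoliubov crossed products and using Theorems \ref{thm:stable} and \ref{thm:absorb}, we get
\[
L(G)*L(\F_\infty)\cong(Q\rtimes\Gamma)*L(\F_\infty)\cong L(\Gamma)*L(\F_\infty)\cong L(\Gamma).
\]

The group $G$ is the fundamental group of a finite graph of finite groups. Finite direct sums of interpolated free group factors and a hyperfinite algebra form a class which is closed under free products amalgamated over finite-dimensional subalgebras \cite{DR}. An HNN extension over such a subalgebra is a corner of such a product \cite{Ueda}. So $L(G)$ belongs to this class. It is a nonamenable factor, since $\Gamma$ is icc and nonamenable and $\sigma$ is mixing. Hence $L(G)$ is an interpolated free group factor, and $L(\Gamma)\cong L(\F_\infty)\cong L(\F_2)$.
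\end{proof}

\section{Some Applications.}

\begin{thm}\label{thm:cat}
Let $X$ be a locally finite two-dimensional CAT$(-1)$ complex whose faces are convex polygons of curvature $-1$. Suppose that an icc group $\Gamma$ acts on $X$ properly and cocompactly by cellular isometries, with critical exponent $\delta<2$. Then $L(\Gamma)\cong L(\F_2)$.
\end{thm}

\begin{proof}
Let $T_f$ be the union of the geodesics which leave $x_f$ in a uniformly random direction. Then $2\pi a(e,f)$ is the length of the radial projection of $e$ to the circle of directions at $x_f$, counted with multiplicity. By CAT$(-1)$ comparison, this length is at most $|e|/\sinh d(e,x_f)$. The sum in (R) therefore converges for $\epsilon<2-\delta$.
\end{proof}

In particular these groups are hyperlinear. The case $X=\mathbb{H}^2$ includes all cocompact Fuchsian groups, with or without torsion.

The next application needs no metric hypothesis.

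\begin{thm}\label{thm:polygon}
Let $X$ be a simply connected locally finite polygonal complex whose vertex links are simple graphs. Suppose that, for some $q\geq1$, every edge lies in at most $q+1$ faces and every face has at least $q+6$ sides. Then $L(\Gamma)\cong L(\F_2)$ for every icc group $\Gamma$ acting properly and cocompactly on $X$ by cellular automorphisms.
\end{thm}

\begin{proof}
Make each $p$-gon out of $p$ equilateral triangles. The corners have angle $2\pi/3$ and the links have girth at least $3$, so $X$ is CAT$(0)$. The angle at each center exceeds $2\pi$. Thus $X$ contains no flat plane, and $\Gamma$ is hyperbolic.

Start $T_f$ with the segment from $x_f$ to the midpoint of a uniformly chosen side. From each midpoint reached, continue to the centers of all the other adjacent faces. From the center of a $p$-gon, continue to the midpoint of one of the $p-5$ sides at cyclic distance at least $3$ from the side of entry. These choices are uniform and independent, and we go around the center on a random side.

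Before these detours are made, the branches are local geodesics, and hence geodesics. So $T_f$ is a straight ray, and each edge can be reached by only one sequence of faces. An edge reached with probability $a$ leads into at most $q$ faces. In each of them, the squares of the probabilities of the next edges sum to $a^2/(p-5)\leq a^2/(q+1)$. So the sum of $a(e,f)^2$ over the edges reached after $n$ further faces is at most $(q/(q+1))^n$, and (R) holds.
\end{proof}

\begin{cor}
Let $k\geq3$ and let
\[
W=\langle s_1,\dots,s_k\mid s_i^2=1,\ (s_is_j)^{m_{ij}}=1\ (i<j)\rangle,\qquad(k+4)/2\leq m_{ij}<\infty.
\]
Then $L(W)\cong L(\F_2)$.
\end{cor}

\begin{proof}
The Davis complex of $W$ has complete graphs as links and $2m_{ij}$-gons as faces, with $k-1$ faces on each edge. It satisfies the hypothesis of Theorem \ref{thm:polygon} with $q=k-2$.

It remains to see that the non-elementary hyperbolic group $W$ is icc, that is, has no nontrivial finite normal subgroup. The fixed set of such a subgroup is nonempty, convex and invariant. It is the whole complex, because geodesics can be extended and the action is cocompact. But $W$ acts freely on the vertices.
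\end{proof}

\begin{rem}
If all labels equal $m$, then $\chi(W)=1-k/2+k(k-1)/(4m)$. This is positive for $2m\leq k+1$, and in that range $\beta_2^{(2)}(W)>0$. On the other hand, (R) implies that $\beta_2^{(2)}=0$, since $1_f=d\omega_f$ with $\omega_f\in\ell^2$. So for each $k$, the corollary misses at most one value of $m$ for which (R) could hold.
\end{rem}

\begin{thm}
Let $X$ be a Fuchsian building with compact chambers, in which each edge lies in at most $q+1$ chambers. Let $\omega$ be the exponential growth rate of its Weyl group $W$ with respect to the standard generators. If $q<\omega$, then $L(\Gamma)\cong L(\F_2)$ for every icc uniform lattice $\Gamma$ in the isometric automorphism group of $X$.
\end{thm}

\begin{proof}
Fix a chamber $f$ and an apartment containing it. Identify the circle of directions at $x_f$ with $\partial W$. Choose the direction of $T_f$ according to a Patterson--Sullivan measure for the word metric of $W$. By \cite{Coo}, this measure has no atoms, and the shadow of the chamber $wf$ has measure at most $C\omega^{-|w|}$.

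The retraction onto the apartment centered at $f$ preserves geodesics from $x_f$ and is isometric on each chamber. At most $q^{|w|}$ chambers are mapped to $wf$, and their edges satisfy $a(e,f)\leq C\omega^{-|w|}$. There are at most $C\omega^n$ elements of $W$ of length $n$. So the chambers at gallery distance $n$ from $f$ contribute at most $C(q/\omega)^n$ to $\sum_ea(e,f)^2$, and (R) holds.
\end{proof}

The bound on $q$ is optimal for right-angled buildings. For such a building of constant thickness $q+1$, the graph product of cyclic groups of order $q+1$ over a cycle is a residually finite uniform lattice. When $q>\omega$ its first $L^2$-Betti number vanishes \cite{DDJO}. Its von Neumann algebra is then strongly $1$-bounded \cite{ShSofic}, and is not a free group factor.

\begin{thebibliography}{DDJO07}

\bibitem[BR76]{BR} O. Bratteli and D. W. Robinson, \emph{Unbounded derivations and invariant trace states}, Comm. Math. Phys. 46 (1976).

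\bibitem[CGMT21]{CGMT} C. Conley, D. Gaboriau, A. Marks and R. Tucker-Drob, \emph{One-ended spanning subforests and treeability of groups}, preprint, 2021.

\bibitem[Coo93]{Coo} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem[DDJO07]{DDJO} M. Davis, J. Dymara, T. Januszkiewicz and B. Okun, \emph{Weighted $L^2$-cohomology of Coxeter groups}, Geom. Topol. 11 (2007).

\bibitem[DR13]{DR} K. Dykema and D. Redelmeier, \emph{The amalgamated free product of hyperfinite von Neumann algebras over finite dimensional subalgebras}, Houston J. Math. 39 (2013).

\bibitem[Gol86]{Goldman} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[Har88]{dlH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I 307 (1988).

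\bibitem[HV95]{dlHV} P. de la Harpe and D. Voiculescu, \emph{A problem on the II$_1$-factors of Fuchsian groups}, Ast\'erisque 232 (1995).

\bibitem[Hum85]{Humphries} S. Humphries, \emph{On weakly distinguished bases and free generating sets of free groups}, Quart. J. Math. Oxford 36 (1985).

\bibitem[Jun07]{Jung} K. Jung, \emph{Strongly $1$-bounded von Neumann algebras}, Geom. Funct. Anal. 17 (2007).

\bibitem[L\'ev17]{Levy} T. L\'evy, \emph{The master field on the plane}, Ast\'erisque 388 (2017).

\bibitem[Lim26]{limit} \emph{Von Neumann algebras of limit groups and free complementation}, arXiv:2612.29318.

\bibitem[Ols93]{Ols} A. Yu. Ol'shanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993).

\bibitem[Ope26]{openai} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026.

\bibitem[Shl09]{ShLower} D. Shlyakhtenko, \emph{Lower estimates on microstates free entropy dimension}, Anal. PDE 2 (2009).

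\bibitem[Shl21]{ShSofic} D. Shlyakhtenko, \emph{Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly $1$-bounded}, J. Operator Theory 85 (2021).

\bibitem[Shl26a]{ShF} D. Shlyakhtenko, \emph{On the II$_1$ factors of Fuchsian groups}, arXiv:2609.11074.

\bibitem[Shl26b]{ShS} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras}, arXiv:2610.19590.

\bibitem[Shl26c]{ShV} D. Shlyakhtenko, \emph{Vanishing of the first $L^2$-Betti number and $W^*$-equivalence}, arXiv:2612.45955.

\bibitem[Ued08]{Ueda} Y. Ueda, \emph{Remarks on HNN extensions in operator algebras}, Illinois J. Math. 52 (2008).

\bibitem[Voi98]{Voi} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, V}, Invent. Math. 132 (1998).

\end{thebibliography}

\end{document}
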